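\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\aCH}{\widehat{\mathrm{CH}}}
\newcommand{\aH}{\widehat H}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
\newcommand{\ac}{\widehat c_1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cv}{cv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
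\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{The Arithmetic Standard Conjectures for Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G40; Secondary 14M15, 14C25}

\begin{abstract}
Gillet and Soul\'e conjectured that arithmetic Chow groups satisfy a hard Lefschetz theorem and a Hodge index theorem. We prove both statements, in every codimension, for all flag varieties $G/P$ of Chevalley groups over $\Z$ and for all their Schubert varieties which are smooth over $\Z$. The polarization is any ample line bundle on $G/P$, with its natural metric or with any torus invariant, arithmetically ample metric. This extends results of K\"unnemann for projective spaces and of Kresch and Tamvakis for Grassmannians of lines. The proof uses an orbifold which parametrizes chains of orbits of a one-parameter subgroup.
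\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a regular scheme, projective and flat over $\Z$, of relative dimension $d$. Let $\aCH^*(X)$ be its arithmetic Chow ring with real coefficients, in the sense of \cite{GS2}. A hermitian line bundle $\overline L$ on $X$ has a first Chern class $\ell:=\ac(\overline L)\in\aCH^1(X)$. Gillet and Soul\'e \cite{GS2} proposed analogues of Grothendieck's standard conjectures for multiplication by $\ell$. In the precise form given in \cite[\S5.3]{So} (see also \cite[Conjecture 1]{KT}), they predict the following whenever $\overline L$ is arithmetically ample and $2p\le d+1$.
\begin{itemize}
\item[(HL)] The map $\ell^{\,d+1-2p}:\aCH^p(X)\to\aCH^{d+1-p}(X)$ is an isomorphism.
\item[(HI)] If $0\ne y\in\aCH^p(X)$ and $\ell^{\,d+2-2p}y=0$, then $(-1)^p\adeg(\ell^{\,d+1-2p}y^2)>0$.
\end{itemize}
For arithmetic surfaces these statements follow from the index theorem of Faltings and Hriljac \cite{Fa,Hr}, and Moriwaki \cite{Mo} proved (HI) for $p=1$ in all dimensions. We refer to \cite{Zh} for their relation with Beilinson's conjectures on height pairings.

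The subject of this paper is the case of a flag variety $X=G/P$. Much is known about its arithmetic intersection theory, through the work of Maillot \cite{Ma}, Tamvakis \cite{Tam}, and Kaiser and K\"ohler \cite{KK}. K\"unnemann \cite{Ku1,Ku2} reduced (HL) and (HI) to a statement about classes with harmonic curvature, and he proved them for projective spaces. By his results and those of Takeda \cite{Tak}, they hold on a flag variety once the norm is multiplied by a sufficiently small constant. Such a rescaling adds a large multiple of the classical Hodge--Riemann form to the relevant quadratic form; see \eqref{E:scale} below. The arithmetic content of the problem is therefore to treat the given metric. Kresch and Tamvakis \cite{KT} did so for the Grassmannian of lines with its Pl\"ucker metric, using estimates for Racah polynomials, and they noted that their criterion does not suffice for general Grassmannians.

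We prove (HL) and (HI), without rescaling, for every $G/P$ and every ample line bundle. In this generality products of harmonic forms need not be harmonic, and our proof does not evaluate any arithmetic intersection number. It also applies to smooth Schubert varieties, which need not be homogeneous.

\subsection{Statement of results}
Let $G$ be a split, semisimple, simply connected group over $\Z$. Fix a split maximal torus, a Borel subgroup and a parabolic subgroup $T\subset B\subset P$, and an ample line bundle $L$ on $G/P$. Each $T$-fixed point $v\in(G/P)(\Z)$ determines a Schubert variety $X_v:=\overline{Bv}$. It also determines, up to sign, an extremal weight section $\sigma_v\in H^0(G/P,L)$ which generates $L$ along $v$. On a Grassmannian, with $L=\mathcal O(1)$, these are the Pl\"ucker coordinates. All metrics are assumed smooth and invariant under complex conjugation.

\begin{thm}\label{T:main}
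Let $X\subset G/P$ be a Schubert variety which is smooth over $\Z$, of relative dimension $d\ge1$; for instance $X=G/P$. Give $L|_X$ a metric with positive curvature such that
\begin{equation}\label{E:small}
\|\sigma_v\|\le1\ \text{ on } X_v(\C),\qquad\text{for every } X_v\subset X .
\end{equation}
Then {\rm(HL)} and {\rm(HI)} hold for $(X,\overline L)$ and all $p$ with $2p\le d+1$.
\end{thm}

Let $K\subset G(\C)$ be the compact form defined by a Chevalley basis, and set $T_c:=K\cap T(\C)$. The \emph{natural metric} on $L$ is the $K$-invariant metric for which the base point of $G/P$ has height zero.

\begin{cor}\label{C:main}
Let $X$ be as in Theorem \ref{T:main}. Then {\rm(HL)} and {\rm(HI)} hold in the following cases:

(a) $L$ carries its natural metric;

(b) $L|_X$ carries any $T_c$-invariant metric for which it is arithmetically ample.
\end{cor}

The proof starts from a method of McMullen \cite{Mc}, de Cataldo and Migliorini \cite{dCM}, and Elias and Williamson \cite{EW}. The Hodge--Riemann relations on the components of an ample divisor give hard Lefschetz on the ambient space, and a deformation argument then fixes the signs. We use an arithmetic version of this method, in which a section of norm at most $1$ contributes an extra integral of the right sign (Proposition \ref{P:induction}). The sections $\sigma_v$ are the natural candidates. The divisor of $\sigma_v$ on $X_v$ is the one appearing in the Chevalley formula, so its components are again Schubert varieties. However, they are usually singular.

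To remove the singularities we construct a tower of weighted blow-ups $Y_n\to\dots\to Y_0=X$. A point of $Y_n$ is a point of $X$ together with a chain of orbits of a one-parameter subgroup which joins it to the fixed point of the open cell. The space $Y_n$ is an orbifold with normal crossing boundary, and the induction works on its strata. Spaces of this kind are algebraic versions of the spaces of broken trajectories in Morse theory. Closely related constructions are the conical blow-ups of MacPherson and Procesi \cite{MP} and Knutson's orbifold resolutions of Richardson varieties \cite{Kn}.

It remains to descend from $Y_n$ to $X$. This step is not formal, because arithmetic Chow groups are infinite dimensional and the K\"ahler form degenerates at each blow-down. It is carried out in Theorem \ref{T:descent} by means of an $L^2$ estimate.

\subsection{Organization of the paper}
Section \ref{S:prelim} fixes notation. In section \ref{S:rings} we define a substitute for the arithmetic Chow ring of an orbifold. In section \ref{S:index} we reduce (HL) and (HI) to the positivity of a quadratic form on primitive cohomology, and we prove the induction step. Section \ref{S:descent} contains the descent theorem, and section \ref{S:chains} the geometry of the tower. Theorem \ref{T:main} and Corollary \ref{C:main} are proved in section \ref{S:proof}, and section \ref{S:examples} gives two examples.

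\section{Preliminaries}\label{S:prelim}

\subsection{Schubert varieties over $\Z$}\label{SS:schubert}
A general reference is \cite[Part II]{Ja}. Write $B=TU$, and let $B^-=TU^-$ be the opposite Borel subgroup. The cell $X_v^\circ:=Uv$ is an affine space over $\Z$, and $X_v$ is the union of the cells $X_u^\circ$ with $u\le v$ in the Bruhat order. We fix $X=X_w$ as in Theorem \ref{T:main}, and we only consider fixed points $v\le w$.

The section $\sigma_v$ is invertible exactly on the translate of the big cell centered at $v$. Let $\Omega_v$ be the intersection of this open set with $X$, and let $S_v:=X\cap U^-v$. There is a $T$-stable subgroup $U_v\subset U$ which acts simply transitively on $X_v^\circ$, and the action gives a $T$-equivariant isomorphism
\begin{equation}\label{E:chart}
X_v^\circ\times S_v= U_v\times S_v\xrightarrow{\ \sim\ }\Omega_v .
\end{equation}
This is \cite[Lemma A.4]{KL}. It comes from a factorization into root subgroups, so it holds over $\Z$. The chart $\Omega_v$ only meets the cells $X_u^\circ$ with $u\ge v$, and $S_v\cap X_u^\circ\neq\emptyset$ for all such $u$.

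Choose a regular dominant cocharacter $\chi:\Gm\to T$ under which the $\sigma_v$ have distinct weights, and write $t\cdot x:=\chi(t)x$. This action contracts $X_v^\circ$ to $v$ as $t\to0$, and it contracts $S_v$ to $v$ as $t\to\infty$. By \eqref{E:chart} the affine scheme $S_v$ is smooth over $\Z$. Lifting a homogeneous basis of the conormal module of $v$ therefore gives
\begin{equation}\label{E:slice}
S_v=\Spec\Z[b_1,\dots,b_r],\qquad b_j(t\cdot x)=t^{-\nu_j}b_j(x),\quad \nu_j>0 .
\end{equation}
There are distinct integers $h(v)$ such that
\begin{equation}\label{E:weights}
(\sigma_u/\sigma_v)(t\cdot x)=t^{h(v)-h(u)}(\sigma_u/\sigma_v)(x).
\end{equation}
If $u>v$, then $\sigma_u/\sigma_v$ is a nonzero function on $S_v$ which vanishes at $v$. Hence $h(u)>h(v)$.

\subsection{Arithmetic Chow groups and heights}
We follow \cite{GS1,GS2} and set $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $\cW$ be smooth and projective over $\Z$. Denote by $A^q$ the space of real $(q,q)$-forms on $\cW(\C)$ on which complex conjugation acts by $(-1)^q$, and by $\widetilde A^q$ its quotient by the forms in $\operatorname{im}\partial+\operatorname{im}\bar\partial$. There is an exact sequence
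\begin{equation}\label{E:GS}
\widetilde A^{p-1}\xrightarrow{\ a\ }\aCH^p(\cW)\longrightarrow \CH^p(\cW)_\R\longrightarrow0 .
\end{equation}
Each class $f$ has a closed curvature form $\cv(f)$. One has $\cv(a(\eta))=dd^c\eta$ and $f\,a(\eta)=a(\cv(f)\eta)$. We usually omit the wedge sign.

We will use the height pairing of \cite[\S2.3]{BGS}. It assigns a real number $(f\mid\cV)$ to a class $f\in\aCH^q(\cW)$ and a cycle $\cV$ of absolute dimension $q$. It is bilinear and satisfies the projection formula, and one has $(f\mid\cW)=\adeg f$ and $(a(\eta)\mid\cV)=\frac12\int_{\cV(\C)}\eta$. Any class $f$ can be represented by a pair $(F,g_F)$, where $F$ meets $\cV$ properly over $\Q$ and $g_F$ is a Green form of logarithmic type. Then
\begin{equation}\label{E:BGS1}
(ff'\mid\cV)=(f'\mid F\cdot\cV)+\frac12\int_{\cV(\C)}g_F\cv(f').
\end{equation}
In particular, if $\cV$ is integral and $s$ is a nonzero rational section on $\cV$ of a hermitian line bundle $\overline M$, then
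\begin{equation}\label{E:BGS2}
(\ac(\overline M)f'\mid\cV)=(f'\mid\dv s)-\int_{\cV(\C)}\log\|s\|\,\cv(f').
\end{equation}

\subsection{Orbifolds}
Our orbifolds are the complex points of smooth, proper, geometrically connected Deligne--Mumford stacks over $\Q$. Forms and metrics are required to be smooth in the orbifold charts, and $A^q$ and $\widetilde A^q$ are defined as above. Cycles and integrals are taken on the coarse space. The Poincar\'e--Lelong formula and the equation for a Green form remain valid against orbifold forms, as one sees by pulling back to the charts. The Hodge decomposition holds on a compact K\"ahler orbifold \cite{Ba}, and the K\"ahler identities are local. Thus we may use the $dd^c$-lemma, the Lefschetz decomposition and the Hodge--Riemann relations. Cohomology has real coefficients.

\section{Arithmetic cohomology of orbifolds}\label{S:rings}

\begin{defn}
An \emph{arithmetic orbifold} of dimension $d$ consists of the following data: a connected smooth projective $\Z$-scheme $\cW$; an integral closed subscheme $\cZ\subset\cW$, flat of relative dimension $d$; and an identification of $\cZ_\Q$ with the coarse space of a stack as above, whose orbifold $Z$ is K\"ahler. We say that $\cZ$ is \emph{Tate} if
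\begin{itemize}
\item[(T1)] the map $\CH^*(\cW)_\R\to H^*(Z)$ is surjective, and
\item[(T2)] the cycle map $\CH_*(\cZ)_\R\to H_*(Z)$ is injective.
\end{itemize}
\end{defn}

Set $R^p(\cZ):=\aCH^p(\cW)\oplus\widetilde A^{p-1}(Z)$, and write its elements as $f+a(\eta)$. Define
\begin{gather*}
\cv(f+a(\eta)):=\cv(f)|_Z+dd^c\eta,\\
(f+a(\eta))(f'+a(\eta')):=ff'+a\bigl(\cv(f)\eta'+\eta\cv(f')+\eta\, dd^c\eta'\bigr),\\
\adeg(f+a(\eta)):=(f\mid\cZ)+\tfrac12\textstyle\int_Z\eta\qquad\text{in degree } d+1 .
\end{gather*}
Then $R^*(\cZ)$ is a commutative graded algebra. Let $\aH^*(\cZ)$ be its quotient by the radical of the pairing $(y,y')\mapsto\adeg(yy')$. Pairing with the classes $a(\eta)$ shows that the elements of the radical have zero curvature. Hence $\cv$ is defined on $\aH^*(\cZ)$.

\begin{lemma}\label{L:exact}
If $\cZ$ is Tate, then the following sequence is exact:
\[0\longrightarrow\widetilde A^{p-1}(Z)\xrightarrow{\ a\ }\aH^p(\cZ)\longrightarrow H^{2p}(Z)\longrightarrow0 .\]
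\end{lemma}

\begin{proof}
Surjectivity on the right is (T1). If $a(\eta)=0$ then $dd^c\eta=0$, so we may take $\eta$ harmonic. By (T1) it pairs to zero with every cohomology class, and thus $\eta=0$.

Now let $y=f+a(\eta)$ have exact curvature. After changing $\eta$ we may assume that $\cv(y)=0$. Represent $f$ by $(F,g_F)$ as in \eqref{E:BGS1}, with $\cV=\cZ$. The cycle $F\cdot\cZ$ is homologically trivial on $Z$. By (T2) it equals $\sum n_i\dv\varphi_i$ for rational functions $\varphi_i$ on integral subschemes $\cV_i\subset\cZ$. Consider the current
\[\Gamma:=g_F|_Z+\sum_i n_i\log|\varphi_i|^2\,\delta_{\cV_i(\C)}+\eta\]
on $Z$. It satisfies $dd^c\Gamma=\cv(y)=0$. Formulas \eqref{E:BGS1} and \eqref{E:BGS2} give $\adeg(yy')=\frac12\Gamma(\cv y')$ for $y'\in\aCH^{d+1-p}(\cW)$, and both sides vanish for $y'=a(\eta')$. By the $dd^c$-lemma, $\Gamma(\cv y')$ depends only on the cohomology class of $\cv(y')$. By Poincar\'e duality it equals $\int_Z\theta\cv(y')$ for some closed form $\theta$. Hence $y=a(\theta)$ in $\aH^p(\cZ)$.
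\end{proof}

The Schubert variety $X$ is paved by affine spaces over $\Z$, so it is Tate for $\cW=X$. Comparing Lemma \ref{L:exact} with \eqref{E:GS} gives
\begin{equation}\label{E:same}
\aH^*(X)=\aCH^*(X).
\end{equation}

We call $\cD\subset\cZ$ a \emph{smooth divisor} if it is an arithmetic orbifold in $\cW$, if $D\subset Z$ is a suborbifold of codimension one, and if a positive multiple of $\cD$ is the divisor of a section on $\cZ$ of a line bundle coming from $\cW$.

Let $M$ be a line bundle on $\cW$ with an orbifold metric over $Z$. Write the norm as $e^{-\varphi/2}\|\cdot\|_0$, where $\|\cdot\|_0$ comes from $\cW(\C)$, and put $\ac(\overline M):=\ac(M,\|\cdot\|_0)+a(\varphi)\in R^1(\cZ)$.

\begin{lemma}\label{L:restrict}
(a) Let $s$ be a section of $M|_\cZ$ with $\dv s=\sum m_j\cD_j$, where the $\cD_j$ are smooth divisors. Then for all $y\in R^d(\cZ)$,
\[\adeg(\ac(\overline M)\,y)=\sum_j m_j\adeg(y|_{\cD_j})-\int_Z\log\|s\|\,\cv(y).\]

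(b) Restriction to a smooth divisor $\cD$ induces a homomorphism $\aH^*(\cZ)\to\aH^*(\cD)$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{E:BGS2} when $y$ comes from $\cW$, and from the Poincar\'e--Lelong formula when $y=a(\eta)$. For (b), note that $R^*(\cZ)\to R^*(\cD)$ is surjective. If $y$ lies in the radical then $\cv(y)=0$. Applying (a) to a section which cuts out a multiple of $\cD$ gives $\adeg((yy')|_\cD)=0$ for all $y'$.
\end{proof}

\section{The Hodge index form}\label{S:index}

Let $\cZ$ be an arithmetic orbifold of dimension $d$. We call $\ell\in R^1(\cZ)$ \emph{K\"ahler} if $\omega:=\cv(\ell)$ is a K\"ahler form, and we fix such a class. Whenever a codimension $p$ is under discussion we write
\[k:=d+1-2p .\]
Let $\cH^p\subset A^p(Z)$ be the space of harmonic forms. For $2p\le d+1$ let $\Prim^p:=\{x\in\cH^p:\omega^kx=0\}$; this is zero if $2p=d+1$. For $2p\le d$ and $x\in\Prim^p$, the form $(-1)^p\omega^{k-1}x^2$ is a positive constant times $|x|^2\omega^d$. Recall also that a closed, pointwise primitive form is harmonic.

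\begin{defn}
The K\"ahler class $\ell$ is \emph{Hodge nonnegative} if $(-1)^p\adeg(\ell^ky^2)\ge0$ whenever $2p\le d$, $y\in R^p(\cZ)$ and $\cv(y)\in\Prim^p$.
\end{defn}

Suppose that $\cZ$ is Tate. For $x\in\Prim^p$ choose $y$ with $\cv(y)=x$, and put
\[Q_\ell(x):=(-1)^p\adeg(\ell^ky^2).\]
By Lemma \ref{L:exact} two choices of $y$ differ by an element of $a(\cH^{p-1})$. Since $\omega^kx=0$, the value does not depend on the choice. Thus $\ell$ is Hodge nonnegative exactly when all the quadratic forms $Q_\ell$ are positive semidefinite. For $c\in\R$ the class $\ell(c):=\ell+a(2c)$ has the same curvature as $\ell$, and for $2p\le d$
\begin{equation}\label{E:scale}
Q_{\ell(c)}(x)=Q_\ell(x)+ck\,(-1)^p\int_Z\omega^{k-1}x^2 .
\end{equation}

\subsection{Reduction to primitive cohomology}
For manifolds the next proposition is essentially due to K\"unnemann \cite{Ku1,Ku2}; compare \cite[\S1]{KT}. We include a proof because we need (HI) on orbifolds.

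\begin{prop}\label{P:criterion}
Let $\cZ$ be Tate, and suppose that $Q_\ell$ is positive definite on every $\Prim^p$. Then {\rm(HI)} holds in $\aH^*(\cZ)$. If $Z$ is a manifold, then {\rm(HL)} holds as well.
\end{prop}

\begin{proof}
Let $\overline H{}^p\subset\aH^p(\cZ)$ consist of the classes with harmonic curvature. Let $N^p$ consist of the classes $a(\eta)$ with $\eta$ orthogonal to $\cH^{p-1}$. By Lemma \ref{L:exact} we have $\aH^p(\cZ)=\overline H{}^p\oplus N^p$, the curvature identifies $N^p$ with $dd^cA^{p-1}$, and the sequence
\[0\longrightarrow\cH^{p-1}\xrightarrow{\ a\ }\overline H{}^p\xrightarrow{\ \cv\ }\cH^p\longrightarrow0\]
is exact. Both $\overline H{}^*$ and $N^*$ are stable under $\ell$, and they are orthogonal for the pairing. We treat them separately.

Let $0\neq a(\eta)\in N^p$ be killed by $\ell^{k+1}$. Then $\zeta:=dd^c\eta$ is nonzero and $\omega^{k+1}\zeta=0$. Put $\theta:=\bar\partial^*\mathsf G\zeta$, where $\mathsf G$ is the Green operator. This form has type $(p,p-1)$, it is $\partial$-exact, and $\bar\partial\theta=\partial\bar\theta=\zeta$. The commutator of $\bar\partial^*$ with multiplication by $\omega$ is a multiple of $\partial$, and $\partial\mathsf G\zeta=0$. Hence $\omega^{k+1}\theta=0$, which means that $\theta$ is primitive. The form $\partial\eta-2\pi i\theta$ is $\bar\partial$-closed and $\bar\theta$ is $\bar\partial$-exact, so Stokes' theorem gives
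\[(-1)^p\int_Z\omega^k\eta\,\zeta=(-1)^{p-1}\int_Z\omega^k\,\partial\eta\wedge\bar\theta=2\pi i\,(-1)^{p-1}\int_Z\omega^k\,\theta\wedge\bar\theta .\]
The right side is positive by the pointwise Hodge--Riemann relations. This is (HI) on $N^*$. On a manifold, $\omega^k:dd^cA^{p-1}\to dd^cA^{d-p}$ is bijective by \cite[Lemma 10.4]{Ku1} (see also \cite[\S1.2]{Zh}), which is (HL) on $N^*$.

We turn to $\overline H{}^*$. Let $2q\le d$ and $x\in\Prim^q$. Any lift of $x$ to $\overline H{}^q$ is sent by $\ell^{\,d+1-2q}$ into $a(\cH^{d-q})$. Since $\cH^{d-q}=\omega^{d-2q}\Prim^q\oplus\,\omega^{d+1-2q}\cH^{q-1}$, there is a unique lift $\widehat x$ such that
\begin{equation}\label{E:Phi}
\ell^{\,d+1-2q}\,\widehat x=a(\omega^{d-2q}\,\Phi x)\qquad\text{with }\Phi x\in\Prim^q .
\end{equation}
Then $\ell^{\,d+2-2q}\widehat x=0$, and the bilinear form associated to $Q_\ell$ is
\begin{equation}\label{E:QPhi}
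Q_\ell(x,x')=\frac{(-1)^q}{2}\int_Z\omega^{d-2q}(\Phi x)\,x' .
\end{equation}
The class $x^\flat:=\ell\widehat x-a(\Phi x)\in\overline H{}^{q+1}$ has curvature $\omega x$, and it is killed by $\ell^{\,d-2q}$.

Now let $y\in\overline H{}^p$ satisfy $\ell^{k+1}y=0$. The Lefschetz decomposition gives $\cv(y)=x_0+\omega x_1$ with $x_0\in\Prim^p$ and $x_1\in\Prim^{p-1}$. Then $y-\widehat x_0-x_1^\flat=a(\vartheta)$, where $\vartheta\in\cH^{p-1}$ and $\omega^{k+1}\vartheta=0$. The classical hard Lefschetz theorem gives $\vartheta=0$. Using $\ell^{k+1}\widehat x_0=\ell^{k+1}x_1^\flat=0$ and $\omega^kx_0=0$, we find
\[\adeg(\ell^k\,\widehat x_0\,x_1^\flat)=0,\qquad \adeg\bigl(\ell^k(x_1^\flat)^2\bigr)=-\frac12\int_Z\omega^{k+1}x_1\,\Phi x_1 .\]
Therefore $(-1)^p\adeg(\ell^ky^2)=Q_\ell(x_0)+Q_\ell(x_1)$, which is positive unless $y=0$. This is (HI) on $\overline H{}^*$. It implies that $\ell^k:\overline H{}^p\to\overline H{}^{d+1-p}$ is injective. Both spaces have the same finite dimension, so (HL) follows.
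\end{proof}

\subsection{The induction step}

\begin{prop}\label{P:induction}
Let $\cZ$ be Tate and let $\ell$ be K\"ahler. Let $\cD_j\subset\cZ$ be finitely many smooth divisors (possibly none), each of them Tate, on which $\ell$ is Hodge nonnegative. Suppose that there are numbers $m_j\ge0$ and an integrable function $g\ge0$ such that
\begin{equation}\label{E:effective}
\adeg(\ell y)=\sum_jm_j\adeg(y|_{\cD_j})+\int_Zg\cv(y)\qquad\text{for all }y\in R^d(\cZ).
\end{equation}
Then $\ell$ is Hodge nonnegative on $\cZ$.
\end{prop}

\begin{proof}
Assume that $Q_\ell$ takes a negative value on $\Prim^p$, so that $2p\le d$. By \eqref{E:scale} there is $c>0$ such that $Q_{\ell'}$ is degenerate on $\Prim^p$, where $\ell':=\ell(c)$. Formulas \eqref{E:Phi} and \eqref{E:QPhi} did not use positivity. Applied to $\ell'$, they give a form $0\ne x\in\Prim^p$ and a lift $\widehat x$ with $(\ell')^k\widehat x=0$ in $\aH^*(\cZ)$. By Lemma \ref{L:restrict}(b) the same equation holds on each $\cD_j$.

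On $\cD_j$ the forms $Q_{\ell'}$ are positive definite, by \eqref{E:scale}. Since $\cD_j$ has dimension $d-1$, Proposition \ref{P:criterion} gives
\[(-1)^p\adeg\bigl((\ell')^{k-1}\widehat x^{\,2}|_{\cD_j}\bigr)\ge0 .\]
The class $\ell'$ satisfies \eqref{E:effective} with $g+c$ in place of $g$. Taking $y=(\ell')^{k-1}\widehat x^{\,2}$, we obtain
\[0=(-1)^p\adeg\bigl((\ell')^k\widehat x^{\,2}\bigr)\ \ge\ \int_Z(g+c)\,(-1)^p\omega^{k-1}x^2>0 .\]
This is a contradiction.
\end{proof}

The next lemma measures the effect of replacing a curvature form by its harmonic part.

\begin{lemma}\label{L:energy}
Let $2p\le d$ and $y\in R^p(\cZ)$. Suppose that $\omega^k\cv(y)=dd^c\beta$ as currents, for an $L^2$ form $\beta$. Choose $\eta$ such that $y':=y+a(\eta)$ has harmonic curvature. Then $\cv(y')\in\Prim^p$ and
\[\bigl|\adeg(\ell^k(y')^2)-\adeg(\ell^ky^2)\bigr|\le\tfrac12\,\|dd^c\eta\|\,\|\beta\|,\qquad \|dd^c\eta\|^2=\|\cv y\|^2-\|\cv y'\|^2 ,\]
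where all norms are $L^2$ norms for $\omega$.
\end{lemma}

\begin{proof}
The form $\omega^k\cv(y')$ is harmonic and exact, hence zero. The difference of the two degrees is therefore
\[\frac12\int_Z\eta\,\omega^k(\cv y+\cv y')=\frac12\int_Z dd^c\eta\wedge\beta ,\]
and we apply the Cauchy--Schwarz inequality. The second formula holds because harmonic forms are orthogonal to exact forms.
\end{proof}

\section{Descent along weighted blow-ups}\label{S:descent}

Let $C\subset Y$ be a connected closed suborbifold of codimension $r\ge1$. A \emph{weighted blow-up} $\pi:Y'\to Y$ along $C$ is an isomorphism away from $C$. In charts along $C$ it is the product of a manifold with the map
\begin{equation}\label{E:model}
\bigl[\bigl((\C^r\setminus0)\times\C\bigr)/\C^*\bigr]\longrightarrow\C^r,\qquad(b,t)\mapsto(t^{\nu_1}b_1,\dots,t^{\nu_r}b_r),
\end{equation}
where $\C^*$ acts with weights $(-\nu_1,\dots,-\nu_r,1)$ and $\nu_j>0$. The exceptional divisor is $E:=\{t=0\}$.

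The source of \eqref{E:model} is a K\"ahler quotient of $\C^{r+1}$, so $\mathcal O(-E)$ has a metric of positive curvature there. Patching by a partition of unity on $Y$ gives a metric whose curvature is positive on $\ker d\pi$. Thus, if $\kappa$ is a K\"ahler class on $Y$, then $N\pi^*\kappa-[E]$ is a K\"ahler class on $Y'$ for $N\gg0$.

Assume that $Y$ is K\"ahler and that $H^*(Y)\to H^*(C)$ is surjective. The map $\pi^*$ is injective by Poincar\'e duality, and comparing the pairs $(Y,C)$ and $(Y',E)$ identifies its cokernel with $H^*(E)/H^*(C)$. The Leray--Hirsch theorem for $E\to C$ then gives
\begin{equation}\label{E:blowup}
H^*(Y')=\pi^*H^*(Y)\oplus\bigoplus_{j=1}^{r-1}[E]^j\,H^*(C).
\end{equation}
Here a class on $C$ acts through any lift to $Y$. In particular $H^*(Y')$ is generated by $H^*(Y)$ and $[E]$. We can now state the descent theorem.

\begin{thm}\label{T:descent}
Let $\cY'\to\cY$ be a birational morphism of arithmetic orbifolds which satisfy {\rm(T1)}, induced by a morphism of their ambient schemes. Suppose that $\pi:Y'\to Y$ is a weighted blow-up along $C$, and that $H^*(Y)\to H^*(C)$ is surjective. Let $\ell\in R^1(\cY)$ and $\alpha\in R^1(\cY')$ be K\"ahler, with $[\cv\alpha]\in\pi^*H^2(Y)-c[E]$ for some $c>0$. If $\ell_\eps:=\pi^*\ell+\eps\alpha$ is Hodge nonnegative for all $\eps>0$, then $\ell$ is Hodge nonnegative.
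\end{thm}

\begin{proof}
Let $d=\dim Y$, $\omega=\cv(\ell)$ and $\omega_\eps=\cv(\ell_\eps)$. We suppress $\pi^*$ from the notation. Write $\cv(\alpha)=\alpha_0+e$, where $\alpha_0$ is a closed form on $Y$ and $[e]=-c[E]$. Then $\omega_\eps=\omega+\eps\alpha_0+\eps e$. By \eqref{E:blowup} there are closed forms $c_i$ on $Y$ and a form $\tau\in A^{r-1}(Y')$ such that
\begin{equation}\label{E:relation}
(\eps e)^r=\sum_{i=1}^r\eps^ic_i\,(\eps e)^{r-i}+dd^c(\eps^r\tau).
\end{equation}
Fix $2p\le d$ and $y\in R^p(\cY)$ with $x:=\cv(y)\in\Prim^p$. Below, a \emph{bounded family} is a family of forms which stays in a bounded subset of a fixed finite dimensional space as $\eps\to0$.

\emph{Step 1: deforming the cohomology class.} Consider the graded space
\[M:=H^*(Y)\oplus M',\qquad M':=\bigoplus_{j=1}^{r-1}\xi^jH^*(C),\]
where $\xi$ and $H^2$ have degree one. For $\eps>0$ we identify $M$ with $H^*(Y')$ by $\xi\mapsto\eps[e]$. By \eqref{E:relation}, multiplication by $[\omega_\eps]$ becomes an operator $\Lambda_\eps$ on $M$ which is polynomial in $\eps$. The operator $\Lambda_0$ is multiplication by $[\omega]+\xi$, subject to $\xi^r=0$.

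The subspace $M'$ is $\Lambda_0$-stable. It is zero if $r=1$, and otherwise it is the cohomology of $C\times\mathbb P^{r-2}$, shifted by one, with a K\"ahler class acting on it. Hence $M'$ and $M/M'$ both satisfy hard Lefschetz with center $d/2$. In particular $\Lambda_0^k$ maps degree $p$ onto degree $p+k=d+1-p$ in $M'$ and in $M/M'$, and therefore also in $M$. Surjectivity in $M'$ shows that $[x]$ lifts to an element of $\ker\Lambda_0^k$. Surjectivity in $M$ shows that the kernels of $\Lambda_\eps^k$ in degree $p$ form a real analytic vector bundle near $\eps=0$.

Extend the lift to a section of this bundle and choose representatives. We obtain closed forms
\[x_\eps=x+\eps\zeta_0+\sum_{j=1}^{r-1}(\eps e)^j\zeta_j\]
such that $\omega_\eps^kx_\eps$ is exact, where the $\zeta_j$ are bounded families of closed forms on $Y$. By (T1) and the $dd^c$-lemma every closed form in $A^p(Y')$ is a curvature. Choosing lifts linearly, we find $y_\eps\in R^p(\cY')$ with $\cv(y_\eps)=x_\eps$ and $y_\eps=y+O(\eps)$ inside a finite dimensional space. By multilinearity and the projection formula,
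\begin{equation}\label{E:limit}
\lim_{\eps\to0}\adeg(\ell_\eps^ky_\eps^2)=\adeg(\ell^ky^2).
\end{equation}

\emph{Step 2: norms.} Write $|\cdot|_\eps$ and $\|\cdot\|_\eps$ for the pointwise and $L^2$ norms defined by $\omega_\eps$. For $\eps\le1$ we have
\[\omega_\eps\ge\omega,\qquad\omega_\eps\ge\eps\cv(\alpha),\qquad\omega_\eps\le\omega_1 .\]
By the first inequality, a form pulled back from $Y$ has uniformly bounded pointwise norm. By the second, a fixed $(q,q)$-form on $Y'$ has pointwise norm $O(\eps^{-q})$. Thus $|\eps e|_\eps$ and $\|x_\eps\|_\eps$ are bounded, and $|\eps^r\tau|_\eps=O(\eps)$. Off $E$ the form $\omega$ is positive definite, so $|\eps e|_\eps\to0$ there. By dominated convergence, $\|\eps e\|_\eps\to0$.

\emph{Step 3: a small potential.} We claim that $\omega_\eps^kx_\eps=dd^c\beta_\eps$ with $\|\beta_\eps\|_\eps\to0$. Expand $\omega_\eps^kx_\eps$ in powers of $\eps e$, use the equality $\omega^kx=0$, and eliminate all powers with exponent at least $r$ by \eqref{E:relation}. The result is
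\[\omega_\eps^kx_\eps=\eps\gamma_0+\sum_{j=1}^{r-1}(\eps e)^j\gamma_j+dd^c\beta'_\eps,\qquad|\beta'_\eps|_\eps=O(\eps),\]
where the $\gamma_j$ are bounded families of closed forms on $Y$. The left side is exact, so \eqref{E:blowup} shows that $\gamma_0$ is exact on $Y$ and that $\gamma_j|_C$ is exact for $j\ge1$. Apply the $dd^c$-lemma on $Y$ and on $C$, and extend forms from $C$ to $Y$, making all choices linearly. We get bounded families $\theta_j$ and $\gamma_j'$ on $Y$ such that
\[\gamma_0=dd^c\theta_0,\qquad\gamma_j=dd^c\theta_j+\gamma_j',\qquad\gamma_j'|_C=0\quad(j\ge1).\]
By the Poincar\'e--Lelong formula there is a function $\psi$ on $Y'$, with logarithmic singularities along $E$, such that $dd^c\psi-e$ is a multiple of $\delta_E$. The form $\gamma_j'$ is closed and its pull-back to $E$ vanishes. Hence $e\gamma_j'=dd^c(\psi\gamma_j')$ as currents, and we may take
\[\beta_\eps:=\beta_\eps'+\eps\theta_0+\sum_{j=1}^{r-1}\Bigl((\eps e)^j\theta_j+\eps\,\psi\,(\eps e)^{j-1}\gamma_j'\Bigr).\]
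The function $\psi$ is square integrable for $\omega_1^d$. By Step 2 every term tends to zero in $\|\cdot\|_\eps$, which proves the claim.

\emph{Step 4.} Since $\ell_\eps$ is Hodge nonnegative, Lemma \ref{L:energy} gives
\[(-1)^p\adeg(\ell_\eps^ky_\eps^2)\ge-\tfrac12\,\|x_\eps\|_\eps\,\|\beta_\eps\|_\eps .\]
The right side tends to zero, and \eqref{E:limit} yields $(-1)^p\adeg(\ell^ky^2)\ge0$.
\end{proof}

\section{Chains of orbits}\label{S:chains}

We return to the smooth Schubert variety $X=X_w$ and to the notation of \S\ref{SS:schubert}.

\subsection{The tower}
List the fixed points of $X$ as $v_1,\dots,v_{n+1}=w$, so that the numbers $h_i:=h(v_i)$ increase. This ordering refines the Bruhat order. The sets
\[X^{(i)}:=X\setminus(X_{v_1}^\circ\cup\dots\cup X_{v_i}^\circ)\qquad(0\le i\le n)\]
are open, and $X^{(n)}=X_w^\circ$. The cell $X_{v_i}^\circ$ is closed in $X^{(i-1)}$, and $\Omega_{v_i}\subset X^{(i-1)}$.

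Let $1\le i\le n$ and $v=v_i$. We define a scheme $\Theta_i$, with a morphism
\[(x,x',t):\Theta_i\longrightarrow X^{(i-1)}\times X^{(i)}\times\A^1,\]
by gluing two pieces. The first is $X^{(i)}\times\Gm$, with coordinates $(x,t)$ and with $x'=t\cdot x$. The second is $X_v^\circ\times(S_v\setminus v)\times\A^1$, with coordinates $(z,b,t)$ and with
\begin{equation}\label{E:step}
x=(z,\,t^{-1}\cdot b),\qquad x'=(t\cdot z,\,b)
\end{equation}
in the chart \eqref{E:chart}. Both formulas extend to $t=0$. The locus $t\ne0$ of the second piece is identified with the locus $x\in\Omega_v$ of the first. Equivalently, $\Theta_i$ is the spectrum of the extended Rees algebra of the weighted filtration along $X_v^\circ$ defined by \eqref{E:slice}, with its vertex removed.

Set $V_0:=X$ and $V_i:=V_{i-1}\times_{X^{(i-1)}}\Theta_i$. This scheme comes with morphisms $x_0,\dots,x_i$ to $X$ and with functions $t_1,\dots,t_i$. If $t_j\ne0$, then $x_j=t_j\cdot x_{j-1}$. If $t_j=0$, then $x_{j-1}\in X_{v_j}^\circ$ and $x_j\in S_{v_j}\setminus v_j$, so the orbit closures of $x_{j-1}$ and $x_j$ meet at $v_j$. Let $\widetilde C_{i+1}\subset V_i$ be the closed subscheme where $x_i\in X_{v_{i+1}}^\circ$. Note that $\widetilde C_{n+1}=V_n$.

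\begin{lemma}\label{L:smooth}
For $0\le i\le n$ the following hold.

(a) The morphism $U\times V_i\to X\times\A^i$ given by $(g\,x_i,t_1,\dots,t_i)$, $g\in U$, is smooth.

(b) Let $v=v_{i+1}$. The morphism $x_i^{-1}(\Omega_v)\to S_v\times\A^i$, given by the second coordinate of $x_i$ in \eqref{E:chart} and by $t_1,\dots,t_i$, is smooth along $\widetilde C_{i+1}$.
\end{lemma}

\begin{proof}
A morphism between smooth $\Z$-schemes is smooth wherever its differential is surjective on the geometric fibers. Part (a) implies that $V_i$ is smooth. It also implies (b), because at a point of $X_v^\circ$ the tangent directions of the $U$-action are killed by the projection to $S_v$.

We prove (a) by induction, the case $i=0$ being clear. The locus $t_i\ne0$ is open in $V_{i-1}\times\Gm$, and there $x_i=t_i\cdot x_{i-1}$. Since $T$ normalizes $U$, (a) holds on this locus. Let $v=v_i$. By (b) for $i-1$ and base change, the morphism
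\[(b,t_1,\dots,t_i):V_i\dashrightarrow(S_v\setminus v)\times\A^i\]
is defined and smooth along $t_i=0$. By \eqref{E:step} the second coordinate of $x_i$ is $b$, and $U_v$ acts simply transitively on the first coordinate. This proves (a) along $t_i=0$.
\end{proof}

The torus $\Gm^i$ acts on $V_i$ by
\[x_j\mapsto s_j\cdot x_j,\qquad t_j\mapsto s_js_{j-1}^{-1}t_j,\qquad\text{where } s_0:=1 .\]
Define the quotient stacks $Y_i:=[V_i/\Gm^i]$ and $C_{i+1}:=[\widetilde C_{i+1}/\Gm^i]\subset Y_i$. Thus $Y_0=X$ and $C_{n+1}=Y_n$. By Lemma \ref{L:smooth} these stacks are smooth over $\Z$, and the divisors $E_j:=\{t_j=0\}$ have relative normal crossings on each of them.

By Lemma \ref{L:smooth}(b), the functions $b_j$ of \eqref{E:slice} for $v=v_i$ pull back to part of a system of coordinates along $\widetilde C_i$. Hence $Y_i\to Y_{i-1}$ is the weighted blow-up along $C_i$, that is, the stack-theoretic Proj of the Rees algebra \cite{ATW,QR}. Its exceptional divisor is $E_i$, and over $\C$ it has the local form \eqref{E:model}. It follows inductively that $Y_i$ is proper over $\Z$, with finite diagonalizable stabilizers. Its coarse space $\cY_i$ is the ordinary Proj of the push-forward of the Rees algebra to $\cY_{i-1}$. Thus $\cY_i$ is projective, and a multiple of $-E_i$ is ample relative to $\cY_{i-1}$.

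These stacks are tame. Therefore the formation of coarse spaces commutes with base change and with passing to closed substacks, and a positive power of any line bundle descends to the coarse space together with its sections; see \cite{AOV}.

\subsection{The strata}
For $1\le i\le n+1$ and $J\subset\{1,\dots,i-1\}$, put
\[Z_{i,J}:=C_i\cap\bigcap_{j\in J}E_j,\qquad Z_{i,J}^\circ:=Z_{i,J}\setminus\bigcup_{j\notin J}E_j .\]
Let $\cZ_{i,J}$ and $\cZ_{i,J}^\circ$ be their coarse spaces. The stack $Z_{i,J}$ is smooth and proper over $\Z$, and $Z_{i,J}^\circ$ is dense in each of its fibers.

\begin{prop}\label{P:strata}
Suppose that $Z_{i,J}$ is not empty. Then it has geometrically irreducible fibers over $\Z$, the cohomology ring of its complex fiber is generated by the classes $[E_j]$, and $\cZ_{i,J}$ satisfies {\rm(T2)}.
\end{prop}

\begin{proof}
Write $J=\{j_1<\dots<j_m\}$, and put $u_l:=v_{j_l}$ for $l\le m$ and $u_{m+1}:=v_i$. Let $V^\circ\subset V_{i-1}$ be the preimage of $Z_{i,J}^\circ$. The points $x_0,x_{j_1},\dots,x_{j_m}$ and the functions $t_j$, $j\notin J$, give an isomorphism
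\begin{equation}\label{E:stratum}
V^\circ\simeq X_{u_1}^\circ\times\prod_{l=1}^m\bigl(S_{u_l}\cap X_{u_{l+1}}^\circ\bigr)\times\Gm^{\,i-1-m}.
\end{equation}

We first work over an arbitrary field $F$. For fixed points $u$ and $v$, consider
\[I:=\{(g,x)\in G\times X_v^\circ:\ g^{-1}x\in U^-u\}.\]
The map $G\to G/P$ has sections over the affine spaces $X_v^\circ$ and $U^-u$, so $I\simeq X_v^\circ\times U^-u\times P$. Consider the open subset of $I$ where $g=g_1g_2$ with $g_1\in U$ and $g_2\in B^-$. The map $(g,x)\mapsto(g,g_1^{-1}x)$ identifies it with $UB^-\times(S_u\cap X_v^\circ)$. By \eqref{E:stratum}, $V^\circ\times(UB^-)^m$ is therefore open in the product of $P^m$ with an affine space. A connected split linear group has no rational Chow groups in positive codimension. Hence $V_F^\circ$ is irreducible, and $\CH^q(V_F^\circ)_\Q=0$ for $q>0$.

The units $t_j$ for $j\notin J$ and $(\sigma_{u_{l+1}}/\sigma_{u_l})(x_{j_l})$ for $1\le l\le m$ are eigenfunctions of $\Gm^{i-1}$ on $V^\circ$. By \eqref{E:weights} their weights span a subgroup of finite index in the character group. So the characters act by zero on the rational equivariant Chow groups of $V_F^\circ$, and these groups coincide with the ordinary ones. By \cite[Theorem 3]{EG} they are also the rational Chow groups of the coarse space $(\cZ_{i,J}^\circ)_F$. The localization sequence now shows that
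\begin{equation}\label{E:span}
\CH_*((\cZ_{i,J})_F)_\Q\ \text{ is spanned by the strata }(\cZ_{i,J'})_F,\ J'\supset J,\ \text{ for every field }F .
\end{equation}

Next we decompose the diagonal, as in \cite{BS}. Apply \eqref{E:span} to the function fields of the subvarieties of $(\cZ_{i,J})_\Q$. By noetherian induction, the class of the diagonal of $(\cZ_{i,J})_\Q$ can be written as $\sum_{J'}[(\cZ_{i,J'})_\Q]\times\beta_{J'}$ for some cycles $\beta_{J'}$ with rational coefficients. Correspondences act on the rational Chow groups and on the cohomology of the coarse space of a smooth proper Deligne--Mumford stack. The diagonal acts as the identity. It follows that the strata span the cohomology, and that the cycle map is injective on $\CH_*((\cZ_{i,J})_\Q)_\Q$. By transversality, the class of each stratum is proportional to a product of the $[E_j]$.

Finally, \eqref{E:span} for finite prime fields shows that every vertical cycle class is a combination of closed fibers of the schemes $\cZ_{i,J'}$. Each such fiber is irreducible, so it is proportional to the divisor of a prime number. Thus $\CH_*(\cZ_{i,J})_\Q=\CH_*((\cZ_{i,J})_\Q)_\Q$, and (T2) follows.
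\end{proof}

\subsection{Line bundles and sections}
We write line bundles additively and omit pull-backs, so that $L$ stands for $x_0^*L$. Define line bundles on $Y_i$ by
\[M_i:=L-\sum_{j=1}^i(h_{i+1}-h_j)E_j\qquad(0\le i\le n).\]
The strata of $Y_n$ will be abbreviated as $Z_J:=Z_{n+1,J}$.

\begin{lemma}\label{L:sections}
Let $Z_J\ne\emptyset$. For every $i$, some positive multiple of $M_i$ has a section on $Y_n$ with no zeros on $Z_J^\circ$. For $M_0=L$ one can take a section $\sigma_v$ such that $x_0(Z_J)\subset X_v$.
\end{lemma}

\begin{proof}
The divisor of $\sigma_u$ is $T$-stable, so on $\Theta_j$ its pull-backs by $x$ and by $x'$ agree away from $t=0$. In the chart \eqref{E:step}, formula \eqref{E:weights} gives $(\sigma_u/\sigma_{v_j})(x)=t^{h(u)-h_j}(\sigma_u/\sigma_{v_j})(x')$. Summing over $j\le i$, we see that the effective divisor $F_u:=\dv(x_i^*\sigma_u)$ satisfies
\[F_u=\dv(x_0^*\sigma_u)-\sum_{j=1}^i(h(u)-h_j)E_j .\]
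Let $l$ be the smallest element of $J\cup\{n+1\}$ which exceeds $i$. On $Z_J^\circ$ we have $x_i\in X_{v_l}^\circ$, so $F_{v_l}$ does not meet $Z_J^\circ$. If $J$ has no element $\le i$, we take the section of $M_i$ with divisor
\[F_{v_l}+(h_l-h_{i+1})(E_1+\dots+E_i).\]
For $i=0$ this is $\sigma_{v_l}$, and $x_0(Z_J)\subset X_{v_l}$ because $Z_J^\circ$ is dense in $Z_J$.

Otherwise let $m\le i$ be the largest such element of $J$. On $Z_J^\circ$ we have $x_i\in S_{v_m}$, so $F_{v_m}$ does not meet $Z_J^\circ$ either. The effective divisor $(h_l-h_{i+1})F_{v_m}+(h_{i+1}-h_m)F_{v_l}$ then defines the required section of $(h_l-h_m)M_i$.
\end{proof}

We now make the $\cY_i$ into arithmetic orbifolds. Put $A_0:=L$ and $\cW_0:=X$. The coefficient of $E_i$ in $M_i$ is negative. So we can choose inductively a positive integral combination $A_i$ of $A_{i-1}$ and $M_i$ which descends to a very ample bundle on $\cY_i$ and whose class on the orbifold $Y_i(\C)$ is K\"ahler. It defines an embedding
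\[\cY_i\subset\cW_i:=\cW_{i-1}\times\mathbb P^{N_i}.\]
Each $A_i$ is a nonnegative combination of $M_0,\dots,M_i$. For $j\le i$, a positive multiple of $E_j$ comes from $\cW_i$.

\begin{cor}\label{C:tower}
(a) Every nonempty $\cZ_J\subset\cW_n$ is a Tate arithmetic orbifold. The nonempty $\cZ_{J\cup\{j\}}$, $j\notin J$, are smooth divisors in it, and their union is the complement of $\cZ_J^\circ$.

(b) Every $\cY_i\subset\cW_i$ satisfies {\rm(T1)}, and $H^*(Y_{i-1}(\C))\to H^*(C_i(\C))$ is surjective for $1\le i\le n$.
\end{cor}

\begin{proof}
Part (a) and the surjectivity in (b) follow from Proposition \ref{P:strata}. Condition (T1) holds for $\cY_0=X$, and it passes from $\cY_{i-1}$ to $\cY_i$ by \eqref{E:blowup}.
\end{proof}

\section{Proofs of the main results}\label{S:proof}

\begin{prop}\label{P:nonneg}
Under the hypotheses of Theorem \ref{T:main}, the class $\ac(\overline L)$ is Hodge nonnegative on $X$.
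\end{prop}

\begin{proof}
For $1\le i\le n$, give $A_i$ an orbifold metric on $Y_i(\C)$ with positive curvature. For each stratum $\cZ_J$, Lemma \ref{L:sections} provides a section of a positive multiple of $A_i$ with no zeros on $\cZ_J^\circ$. These sections are finite in number. After rescaling the metrics of the $A_i$ by constants, we may assume that they all have norm at most $1$. By Lemma \ref{L:sections} and \eqref{E:small}, the bundle $\overline L$ also has a section with no zeros on $\cZ_J^\circ$ and with norm at most $1$ on $\cZ_J(\C)$.

For arbitrary $\eps_1,\dots,\eps_n>0$ consider the K\"ahler classes
\[\ell_i:=\ac(\overline L)+\sum_{j=1}^i\eps_j\,\ac(\overline A_j)\in R^1(\cY_i).\]
On $\cZ_J$, each of the chosen sections has an effective divisor supported on the $\cZ_{J\cup\{j\}}$. Lemma \ref{L:restrict}(a) therefore shows that $\ell_n|_{\cZ_J}$ satisfies \eqref{E:effective} with $m_j\ge0$ and $g\ge0$. By Corollary \ref{C:tower}(a), Proposition \ref{P:induction} and induction on the dimension, $\ell_n$ is Hodge nonnegative on every $\cZ_J$. In particular this holds on $\cZ_\emptyset=\cY_n$.

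By Corollary \ref{C:tower}(b), Theorem \ref{T:descent} applies to $\cY_i\to\cY_{i-1}$ with $\alpha=\ac(\overline A_i)$. So if $\ell_i$ is Hodge nonnegative for all choices of the $\eps_j$, then the same is true of $\ell_{i-1}$. After $n$ steps we reach $\ell_0=\ac(\overline L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\ell=\ac(\overline L)$ and $\omega=\cv(\ell)$. By \eqref{E:same} and Proposition \ref{P:criterion}, it is enough to show that $Q_\ell(x)>0$ for $2p\le d$ and $0\ne x\in\Prim^p$. We obtain the strict inequality by varying the metric.

The function $-\log\|\sigma_w\|$ is nonnegative and strictly plurisubharmonic on $X_w^\circ(\C)$. Since $d\ge1$, the set $O\subset X_w^\circ(\C)$ where it is positive is open and dense in $X(\C)$. Choose a smooth, conjugation invariant function $\varphi\ge0$, with compact support in $O$, such that
\[\delta:=(-1)^p\int_{X(\C)}\varphi\,\omega^{k-1}x^2>0 .\]
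Multiplying the norm by $e^{t\varphi/2}$ replaces $\ell$ by $\ell_t:=\ell-a(t\varphi)$, whose curvature is $\omega_t=\omega-t\,dd^c\varphi$. The support of $\varphi$ does not meet $X_v(\C)$ for $v<w$. Hence for small $t>0$ the new metric still satisfies the hypotheses of the theorem, and $\ell_t$ is Hodge nonnegative by Proposition \ref{P:nonneg}.

Choose $y$ with $\cv(y)=x$. Since $\omega^kx=0$, we have $\omega_t^kx=dd^c\beta_t$ with
\[\beta_t=-t\varphi\sum_{j=0}^{k-1}\omega_t^j\,\omega^{k-1-j}x=O(t).\]
Let $x_t=x+dd^c\eta_t$ be the $\omega_t$-harmonic part of $x$. It is primitive, so its squared $L^2$ norm for $\omega_t$ is a fixed multiple of $\int\omega_t^{k-1}x_t^2$. This integral does not depend on $t$. The second formula of Lemma \ref{L:energy} now gives $\|dd^c\eta_t\|\to0$, and the first gives
\[0\le(-1)^p\adeg(\ell_t^ky^2)+o(t)=Q_\ell(x)-\frac{k\delta}{2}\,t+o(t).\]
Therefore $Q_\ell(x)>0$.
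\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
In both cases the metric is $T_c$-invariant and has positive curvature. The function $\rho_v:=-\log\|\sigma_v\|$ is then plurisubharmonic and $T_c$-invariant on $X_v^\circ(\C)$. For $x$ in this cell, the mean value inequality on the disc $\{t\cdot x:|t|\le1\}$, whose center is $v$, gives $\rho_v(x)\ge\rho_v(v)$. Since $\sigma_v$ generates $L$ along $v\in X(\Z)$, the number $\rho_v(v)$ is the height of $v$. Thus \eqref{E:small} holds as soon as all fixed points have nonnegative height.

In case (b) these heights are positive. In case (a) they are zero, because the Weyl group has representatives in $G(\Z)\cap K$. The corollary follows from Theorem \ref{T:main}.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}[Flags in a Euclidean lattice]
Give $\R^N$ an arbitrary Euclidean norm. Suppose that $\Z^N$ has a basis $e_1,\dots,e_N$ whose Gram--Schmidt vectors $e_1^*,\dots,e_N^*$ all have length at least $1$. Let $X$ be the scheme of flags $\mathcal S_1\subset\dots\subset\mathcal S_m\subset\Z^N$ of given distinct ranks between $1$ and $N-1$. Let $\overline L=\bigotimes_i(\det\mathcal S_i)^{-n_i}$, where $n_i>0$, with the induced metric.

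Take $B$ to be upper triangular in the basis $(e_j)$. A subspace in the Schubert cell of a Grassmannian indexed by $I\subset\{1,\dots,N\}$ has a basis $(f_j)_{j\in I}$ with $f_j\in e_j+\langle e_1,\dots,e_{j-1}\rangle$. The Pl\"ucker coordinate $\sigma_I$ takes the value $1$ on $\bigwedge_{j\in I}f_j$. The coefficient of $\bigwedge_{j\in I}e_j^*$ in this vector is also $1$, so its norm is at least $\prod_{j\in I}\|e_j^*\|\ge1$. Hence $\|\sigma_I\|\le1$ on the cell. Taking products gives \eqref{E:small}, so (HL) and (HI) hold for $(X,\overline L)$. Here the metric need not be $T_c$-invariant.
\end{example}

\begin{example}[Odd symplectic Grassmannians]
Let $H\subset\Z^{2m+2}$ be the $B$-stable hyperplane in the standard representation of $\mathrm{Sp}_{2m+2}$, and let $2\le r\le m$. Let $X$ be the scheme of isotropic subspaces $V\subset H$ of rank $r$. Over any field the alternating form on $H$ has a one dimensional kernel. It follows that the linearized isotropy condition $\operatorname{Hom}(V,H/V)\to\bigwedge^2V^*$ is surjective, so $X$ is smooth over $\Z$. Its complex fiber is a non-homogeneous Schubert variety in the symplectic Grassmannian \cite{Mi}. By Corollary \ref{C:main}(a), both (HL) and (HI) hold on $X$ for the Pl\"ucker bundle with its Fubini--Study metric.
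\end{example}

\begin{thebibliography}{99}

\bibitem{AOV} D.~Abramovich, M.~Olsson and A.~Vistoli, \emph{Tame stacks in positive characteristic}, Ann. Inst. Fourier \textbf{58} (2008).

\bibitem{ATW} D.~Abramovich, M.~Temkin and J.~W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory \textbf{18} (2024).

\bibitem{Ba} W.~L.~Baily, \emph{The decomposition theorem for $V$-manifolds}, Amer. J. Math. \textbf{78} (1956).

\bibitem{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem{BGS} J.-B.~Bost, H.~Gillet and C.~Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. \textbf{7} (1994).

\bibitem{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

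\bibitem{EG} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998).

\bibitem{EW} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. \textbf{180} (2014).

\bibitem{Fa} G.~Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. \textbf{119} (1984).

\bibitem{GS1} H.~Gillet and C.~Soul\'e, \emph{Arithmetic intersection theory}, Publ. Math. IH\'ES \textbf{72} (1990).

\bibitem{GS2} H.~Gillet and C.~Soul\'e, \emph{Arithmetic analogs of the standard conjectures}, in Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, Amer. Math. Soc., 1994.

\bibitem{Hr} P.~Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. \textbf{107} (1985).

\bibitem{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{KK} C.~Kaiser and K.~K\"ohler, \emph{A fixed point formula of Lefschetz type in Arakelov geometry III: representations of Chevalley schemes and heights of flag varieties}, Invent. Math. \textbf{147} (2002).

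\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. \textbf{53} (1979).

\bibitem{Kn} A.~Knutson, \emph{Stable map quotients (and orbifold log resolutions) of Richardson varieties}, preprint, 2025.

\bibitem{KT} A.~Kresch and H.~Tamvakis, \emph{Standard conjectures for the arithmetic Grassmannian $G(2,N)$ and Racah polynomials}, Duke Math. J. \textbf{110} (2001).

\bibitem{Ku1} K.~K\"unnemann, \emph{Arakelov Chow groups of abelian schemes, arithmetic Fourier transform, and analogues of the standard conjectures of Lefschetz type}, Math. Ann. \textbf{300} (1994).

\bibitem{Ku2} K.~K\"unnemann, \emph{Some remarks on the arithmetic Hodge index conjecture}, Compositio Math. \textbf{99} (1995).

\bibitem{MP} R.~MacPherson and C.~Procesi, \emph{Making conical compactifications wonderful}, Selecta Math. \textbf{4} (1998).

\bibitem{Ma} V.~Maillot, \emph{Un calcul de Schubert arithm\'etique}, Duke Math. J. \textbf{80} (1995).

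\bibitem{Mc} P.~McMullen, \emph{On simple polytopes}, Invent. Math. \textbf{113} (1993).

\bibitem{Mi} I.~A.~Mihai, \emph{Odd symplectic flag manifolds}, Transform. Groups \textbf{12} (2007).

\bibitem{Mo} A.~Moriwaki, \emph{Hodge index theorem for arithmetic cycles of codimension one}, Math. Res. Lett. \textbf{3} (1996).

\bibitem{QR} M.~H.~Quek and D.~Rydh, \emph{Weighted blow-ups}, preprint.

\bibitem{So} C.~Soul\'e, \emph{Hermitian vector bundles on arithmetic varieties}, in Algebraic geometry (Santa Cruz, 1995), Proc. Sympos. Pure Math. \textbf{62}, Part 1, Amer. Math. Soc., 1997.

\bibitem{Tak} Y.~Takeda, \emph{A relation between standard conjectures and their arithmetic analogues}, Kodai Math. J. \textbf{21} (1998).

\bibitem{Tam} H.~Tamvakis, \emph{Arithmetic intersection theory on flag varieties}, Math. Ann. \textbf{314} (1999).

\bibitem{Zh} S.-W.~Zhang, \emph{Standard conjectures and height pairings}, arXiv:2009.07089.

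\end{thebibliography}

\end{document}
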